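\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\done}{\hfill $\square$\medskip}

\begin{document}

\title{Monge's problem and needle decomposition under a Ricci bound with no bound on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Monge's problem for the cost $d^p$, $1\le p<\infty$, between any two absolutely continuous measures on an $\RCD(K,\infty)$ space. The distance is approximated by $m$-twisted costs, whose optimal plans are mixtures of finitely many graphs, and Kantorovich duality controls how these graphs overlap. We also obtain a needle decomposition of such spaces and, for $p>1$, the uniqueness of the optimal plan.
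\end{abstract}

\section{Introduction}
Let $(X,d)$ be a complete separable metric space, and let $\mm$ be a Borel measure on $X$ that is finite on bounded sets. Fix $1\le p<\infty$ and two probability measures $\mu,\nu$ with finite $p$-th moments. Monge's problem asks for a Borel map attaining
\[\inf\Big\{\int_X d^p(x,Tx)\,d\mu;\ T_\#\mu=\nu\Big\}.\qquad\qquad (M_p)\]
Writing $\Pi(\mu,\nu)$ for the measures on $X\times X$ with marginals $\mu$ and $\nu$, its relaxation is
\[\inf\Big\{\int_{X\times X} d^p(x,y)\,d\gamma;\ \gamma\in\Pi(\mu,\nu)\Big\}.\qquad\qquad (MK_p)\]

Monge's own case is $p=1$. After the work of Sudakov \cite{Su}, it was solved in Euclidean space in \cite{EG,CFM,TW,Am} and on Riemannian manifolds in \cite{FM}. The solution cuts the space into geodesics along which the mass moves. Klartag \cite{Kl} showed that these geodesics, called needles, inherit the lower Ricci bound of the manifold.

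The curvature-dimension condition $\CD(K,N)$ of Lott, Sturm and Villani \cite{LV,St}, and its Riemannian version $\RCD(K,N)$, give a meaning to Ricci bounds on non-smooth spaces. For $N<\infty$, under suitable non-branching assumptions, the picture is complete. We refer to \cite{BC,Ca2} for $(M_1)$, to \cite{Gi,GRS,CH,CM2,Ke2} for $p>1$, to \cite{CM1} for the needle decomposition, and to \cite{ACCMS} for the independence of the curvature condition from $p$. Apart from the case $p=2$, these results rest on contracting a set towards a point with a controlled loss of volume. No such control exists when $N=\infty$.

For $\RCD(K,\infty)$ spaces \cite{AGS}, Rajala and Sturm \cite{RS} solved $(M_2)$ when both marginals are absolutely continuous. Problem $(M_1)$ has been solved in some linear spaces of infinite dimension, namely the Wiener space \cite{Ca1} and Hilbert spaces with certain Gaussian measures \cite{No}. As far as we know, on a general $\RCD(K,\infty)$ space $(M_p)$ has remained open for every $p\neq2$, and so has the needle decomposition. We settle both questions.

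Geodesics $\omega:[0,1]\to X$ are minimizing and have constant speed, and we put $e_t(\omega)=\omega_t$. A \emph{geodesic plan} is a finite Borel measure $\pi$ on the set of geodesics. It is \emph{$p$-optimal} if $(e_0,e_1)_\#\pi$ is optimal for $d^p$ between its own marginals. We set $\Ent(\rho\,\mm)=\int\rho\log\rho\,d\mm$, and $\Ent=+\infty$ on measures that are not absolutely continuous. Our only assumption on the space concerns the quadratic cost.

\begin{definition}\label{CK}
Let $K\in\R$. The space $(X,d,\mm)$ satisfies $(C_K)$ if any two probability measures $\mu,\nu$ with bounded supports and bounded densities are joined by exactly one $2$-optimal geodesic plan $\pi$, the map $e_0$ is injective on a set of full $\pi$-measure, and for all $t\in[0,1]$
\begin{equation}\label{ent}
\Ent\big((e_t)_\#\pi\big)\le(1-t)\Ent(\mu)+t\,\Ent(\nu)-\frac K2t(1-t)\int d^2(\omega_0,\omega_1)\,d\pi .
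\end{equation}
\end{definition}

Every $\RCD(K,\infty)$ space satisfies $(C_K)$. Indeed, the existence of a plan obeying (\ref{ent}) is the condition $\CD(K,\infty)$, and the rest is the theorem of Rajala and Sturm (\cite{RS}; see also \cite{GRS}, Theorem 1.2). By \cite{RS}, the same is true of every geodesic strong $\CD(K,\infty)$ space. Our main result is the following.

\begin{theorem}\label{main}
Let $(X,d,\mm)$ satisfy $(C_K)$, and let $1\le p<\infty$. Let $\mu,\nu\ll\mm$ be probability measures with finite $p$-th moments. Then there is a Borel map $T$ such that $(\mathrm{Id}\times T)_\#\mu$ solves $(MK_p)$. In particular, $T$ solves $(M_p)$. If $p>1$, this is the only solution of $(MK_p)$.
\end{theorem}

For $p=1$ the theorem comes from a decomposition of the space. Given a $1$-Lipschitz function $u$, a \emph{ray} of $u$ is an isometric map $\xi:I_\xi\to X$, defined on a nonempty open interval, such that $u(\xi(s))=s$. We denote the set of rays by $\Xi$. A function $V$ on an interval is \emph{$K$-convex} if $V(s)-Ks^2/2$ is convex.

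\begin{theorem}\label{needle}
Let $(X,d,\mm)$ satisfy $(C_K)$. Let $f\in L^1(\mm)$ be nonzero, with $\int f\,d\mm=0$, and assume that $|f|\,\mm$ has a finite first moment. Then there are a $1$-Lipschitz function $u$, a Borel set $E\subset X$, a Borel map $Q:E\to\Xi$ and a finite measure $q$ on $\Xi$ such that:
\begin{enumerate}
\item $f=0$ almost everywhere outside $E$.
\item $\mm|_E=\int\mm_\xi\,dq(\xi)$, where for $q$-a.e.\ $\xi$ the measure $\mm_\xi$ is concentrated on $Q^{-1}(\xi)$ and equals $\xi_\#(e^{-V_\xi(s)}ds)$ for a $K$-convex function $V_\xi:I_\xi\to\R$.
\item $\int f^+d\mm_\xi=\int f^-d\mm_\xi=1$ for $q$-a.e.\ $\xi$.
\item Some $\gamma\in\Pi(f^+\mm,f^-\mm)$ is concentrated on pairs with $Q(x)=Q(y)$ and $u(y)-u(x)=d(x,y)$.
\end{enumerate}
\end{theorem}

The curvature bound also passes to the other exponents, in the form studied in \cite{Ke1,ACCMS}.

\begin{theorem}\label{cdp}
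Let $(X,d,\mm)$ satisfy $(C_K)$, and let $1\le p<\infty$. Any two probability measures with bounded supports and bounded densities are joined by a $p$-optimal geodesic plan that satisfies (\ref{ent}).
\end{theorem}

For finite $N$, only the source has to be absolutely continuous in $(M_1)$. This is no longer true here. A separable Hilbert space with a nondegenerate Gaussian measure is an $\RCD(0,\infty)$ space \cite{AGS}, and we have the following observation.

\begin{proposition}\label{ex}
Let $\mm$ be a nondegenerate centered Gaussian measure on a separable Hilbert space of infinite dimension. There is a probability measure $\nu$ with finite moments such that no solution of $(MK_1)$ between $\mm$ and $\nu$ is induced by a map.
\end{proposition}

Our approach is related to an idea of Moameni \cite{Mo}. He calls a cost $m$-twisted if $y\mapsto D_xc(x,y)$ is at most $m$-to-one. He regards an optimal plan as a mixture of graphs, uses duality to count the graphs that can pass over one point, and arrives at
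\begin{equation}\label{graphs}
\gamma=\sum_{n=1}^m\alpha_n(\mathrm{Id}\times T_n)_\#\mu .
\end{equation}
The distance is not $m$-twisted for any $m$. However, on bounded sets it is a uniform limit of minima of $m$ quadratic costs, and in Euclidean space such a minimum is $m$-twisted wherever it is differentiable. Under $(C_K)$ its optimal plans still have the form (\ref{graphs}), and the curvature bound applies to each graph separately. The new step is to carry out the count at the \emph{intermediate} points of the transport. This gives a density bound independent of $m$, which takes the place of the contraction towards a point.

Several other ingredients are borrowed. Bounds on interpolating densities were used for the distance cost in \cite{Sa,Ca1}. Extracting quadratic transports from transport rays is an idea of Cavalletti \cite{Ca2}. Slicing a plan by the level of an intermediate potential, and the monotonicity of that level in time, come from \cite{CMi,ACCMS}. The volume comparison that ends the uniqueness proof is that of \cite{Gi,CH}.

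Section 2 collects what we need about geodesic plans. Section 3 treats the distance cost and proves Theorem \ref{needle}, the case $p=1$ of Theorem \ref{main}, and Proposition \ref{ex}. Section 4 treats $p>1$ and proves Theorem \ref{cdp}.

\section{Geodesic plans and the quadratic cost}
From now on $(C_K)$ is assumed. Plans need not have mass one, and densities are taken with respect to $\mm$.

We use the following standard facts (\cite{V}, Theorems 4.1, 4.6 and 5.10). Let $c$ be a bounded Lipschitz cost on a product of complete separable metric spaces. Optimal plans exist, and there are bounded Lipschitz potentials with $\psi(y)-\varphi(x)\le c(x,y)$ such that a plan is optimal exactly when equality holds on its support. A plan is optimal exactly when it is concentrated on a $c$-cyclically monotone set. For $c=d$ and marginals with finite first moments, one can take $\varphi=\psi=u$ with $u$ $1$-Lipschitz on $X$. A measure dominated by an optimal plan is optimal. If an optimal plan is cut into countably many pieces, and each piece is replaced by an optimal plan with the same marginals, the sum is again optimal.

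We also use disintegration, inner regularity, the universal measurability of analytic sets, and the fact that a map between standard Borel spaces with analytic graph is Borel \cite{Bo}. A map is \emph{essentially injective} for a measure if it is injective on a Borel set of full measure. This is the case exactly when almost all conditional measures on its fibers are Dirac masses. The property passes from the restrictions of a measure to an increasing sequence of sets to the restriction to their union.

\begin{proposition}\label{quad}
Let $\gamma$ be a finite measure on $X\times X$ with bounded support and absolutely continuous marginals, concentrated on a $d^2$-cyclically monotone set. There is exactly one geodesic plan $\pi$ with $(e_0,e_1)_\#\pi=\gamma$. For each $t\in[0,1]$ the map $e_t$ is essentially injective, $(e_t)_\#\pi$ has a density $\rho_t$, and
\begin{equation}\label{point}
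\rho_t(\omega_t)\le\rho_0(\omega_0)^{1-t}\rho_1(\omega_1)^t\,e^{-\frac K2t(1-t)d^2(\omega_0,\omega_1)}\qquad\text{for $\pi$-a.e. }\omega .
\end{equation}
In particular, $\gamma$ is concentrated on the graph of an injective Borel map.
\end{proposition}
\textbf{Proof.} Suppose first that the marginals have bounded densities, and let $\pi$ be given by $(C_K)$. Fix Borel sets $A,B$ and cut $\gamma$ along the four rectangles that they determine. The marginals of each piece are joined by a $2$-optimal geodesic plan, whose endpoints lie in the same rectangle. Since $\gamma$ is optimal, the sum of these four plans is $2$-optimal, so it equals $\pi$. Hence $(e_0,e_1)_\#\pi(A\times B)=\gamma(A\times B)$, and $\pi$ is the unique lift of $\gamma$. The map $e_0$ is essentially injective, and so is $e_1$ by reversal of time. By (\ref{ent}), $(e_t)_\#\pi\ll\mm$.

These conclusions extend to general $\gamma$ by restricting to $\{\rho_0(x)\le k,\ \rho_1(y)\le k\}$ and letting $k\to\infty$. For $0<t<1$, the restrictions of $\pi$ to the time intervals $[0,t]$ and $[t,1]$ are $2$-optimal and have absolutely continuous end marginals. Thus $\omega_t$ determines both parts of $\omega$, and $e_t$ is essentially injective.

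Finally, let $F$ be a Borel set of positive $\pi$-measure on which $\log\rho_s(\omega_s)$ is bounded for $s=0,t,1$. By injectivity, the density of $(e_s)_\#(\pi|_F)$ at $\omega_s$ is $\rho_s(\omega_s)$ for a.e.\ $\omega\in F$. By uniqueness, $\pi|_F/\pi(F)$ satisfies (\ref{ent}). The terms $\log\pi(F)$ cancel, and what remains is the integral over $F$ of the logarithm of (\ref{point}). As $F$ is arbitrary, (\ref{point}) follows. \done

The space need not be locally compact, so compactness has to come from density bounds. We write $\|\cdot\|_*$ for the norm dual to the bounded Lipschitz functions. It metrizes the weak convergence of finite positive measures.

\begin{lemma}\label{comp}
Let $\pi_k$ be geodesic plans with the same end marginals, whose curves lie in a closed bounded set $B$. Suppose that for each $t\in(0,1)$ there are a constant $M_t$ and measures $\lambda_{k,t}\le M_t\,\mm|_B$ with $\|(e_t)_\#\pi_k-\lambda_{k,t}\|_*\to0$. Then a subsequence converges weakly to a geodesic plan $\pi$ with $(e_t)_\#\pi\le M_t\,\mm$ for all $t\in(0,1)$.
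\end{lemma}
\textbf{Proof.} The positive measures dominated by $M_t\,\mm|_B$ form a weakly compact set. So the sequence $(e_t)_\#\pi_k$ is relatively compact, hence tight, and its limit points belong to that set. Geodesics in $B$ are equi-Lipschitz. Since $X$ is complete, those which lie in a prescribed compact set at each rational time of $(0,1)$ form a compact set. Hence $(\pi_k)$ is tight. \done

\begin{lemma}\label{cont}
Let $\pi$ be a geodesic plan with bounded support such that $(e_t)_\#\pi\le M\mm$ for all $t\in[0,1]$. For every Borel set $A\subset X$, the map $t\mapsto\chi_A\circ e_t$ is continuous from $[0,1]$ to $L^1(\pi)$.
\end{lemma}
\textbf{Proof.} This is clear when $\chi_A$ is replaced by a bounded continuous function $g$. If the bounded set $B$ contains the curves, then $\|(\chi_A-g)\circ e_t\|_{L^1(\pi)}\le M\|\chi_A-g\|_{L^1(\mm|_B)}$ for all $t$. The right side can be made arbitrarily small. \done

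\section{Optimal plans for the distance cost}
We begin with the estimate on which everything else depends. Put $K^-=\max(-K,0)$.

\begin{proposition}\label{key}
Let $\mu,\nu\le\mm$ have equal masses and be supported in a set of diameter at most $D$. They are joined by a $1$-optimal geodesic plan $\pi$ such that
\[(e_t)_\#\pi\le 2\,e^{K^-D^2/8}\,\mm\qquad\text{for all }t\in[0,1].\]
\end{proposition}
\textbf{Proof.} Let $0<\eps<1$ and $m=\lceil D/\eps\rceil$. Define
\[c_n(x,y)=\frac{d^2(x,y)}{2n\eps}+\frac{n\eps}2+\eps^3n^2,\qquad c=\min_{1\le n\le m}c_n .\]
We have $c_n-d=(d-n\eps)^2/(2n\eps)+\eps^3n^2$. Choosing $n$ with $|d-n\eps|\le\eps$, we find that on the supports
\begin{equation}\label{approx}
d\le c\le d+\eps/2+\eps(D+1)^2 .
\end{equation}
Let $\gamma\in\Pi(\mu,\nu)$ be optimal for $c$, with potentials $\varphi,\psi$. Then $\psi(y)-\varphi(x)\le c_n(x,y)$ for every $n$. Let $\Gamma_n$ be the set where equality holds, and write $\gamma=\sum_n\gamma_n$ with $\gamma_n$ concentrated on $\Gamma_n$. Each $\Gamma_n$ is $d^2$-cyclically monotone. By Proposition \ref{quad}, $\gamma_n$ lies on a graph, so $\gamma$ has the form (\ref{graphs}). Let $\pi_n$ be the geodesic plan lifting $\gamma_n$.

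We think of a curve of $\pi_n$ as made of $n$ equal steps. Steps of different curves are compared through the inequality
\begin{equation}\label{cs}
(k\tau+l\tau')^2\le(k+l)(k\tau^2+l\tau'^2),\qquad k,l\ge0 .
\end{equation}

{\it Claim 1.} For each $k\ge0$ there is a Borel map $R_k:X\to X$ such that $\omega_0=R_k(\omega_{k/n})$ for all $n\ge k$ and $\pi_n$-a.e.\ $\omega$.

Take $R_0=\mathrm{Id}$ and let $k\ge1$. Let $\omega$ have endpoints $(x,y)\in\Gamma_n$, and put $z=\omega_{k/n}$ and $\tau=d(x,y)/n$. For $x'\in\operatorname{supp}\mu$, the triangle inequality and (\ref{cs}) give
\[\frac{d^2(x',y)}n\le\frac{d^2(x',z)}k+(n-k)\tau^2,\]
with equality when $x'=x$. Therefore
\[\varphi(x)-\varphi(x')\le c_n(x',y)-c_n(x,y)\le\frac{d^2(x',z)-d^2(x,z)}{2k\eps}.\]
The two ends do not involve $n$. Summing along cycles, we see that $\sum_{n\ge k}(e_0,e_{k/n})_\#\pi_n$ is concentrated on a $d^2$-cyclically monotone set. Its marginals are absolutely continuous, and Proposition \ref{quad} proves the claim.

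\medskip
{\it Claim 2.} Let $\omega,\omega'$ have endpoints $(x,y)\in\Gamma_n$ and $(x',y')\in\Gamma_{n'}$, where $n=k+l$ and $n'=k'+l'$ for integers $0\le k<k'$ and $0\le l<l'$. Then $\omega_{k/n}\ne\omega'_{k'/n'}$.

Otherwise, with $\tau=d(x,y)/n$ and $\tau'=d(x',y')/n'$, we would have $d(x,y')\le k\tau+l'\tau'$ and $d(x',y)\le k'\tau'+l\tau$. The integers $k+l'$ and $k'+l$ lie between $n$ and $n'$. By (\ref{cs}),
\[c_{k+l'}(x,y')+c_{k'+l}(x',y)\le c_n(x,y)+c_{n'}(x',y')-2\eps^3(k'-k)(l'-l).\]
But the left side is at least $\psi(y)+\psi(y')-\varphi(x)-\varphi(x')=c_n(x,y)+c_{n'}(x',y')$. This proves the claim.

\medskip
We now count the graphs at a time $0<t\le1/2$. Put
\[k(n)=\lfloor tn\rfloor,\qquad l(n)=n-k(n),\qquad t_n=k(n)/n\le t.\]
Both $k$ and $l$ are nondecreasing. The function $l$ takes each value at most twice, and $k$ takes each value at most $1+1/t$ times.

Let $f_n,h_n,g_n$ be the densities of the marginals of $\pi_n$ at the times $0,t_n,1$. We choose them so that $\sum f_n\le1$ and $\sum g_n\le1$ everywhere. Set $C=e^{K^-D^2/8}$ and $\mathcal N(z)=\{n;\ h_n(z)>0\}$. By Claim 1 and (\ref{point}), for $\mm$-a.e.\ $z$ and each $n\in\mathcal N(z)$ there is a geodesic $\omega$ with endpoints in $\Gamma_n$ such that $\omega_{t_n}=z$, $\omega_0=R_{k(n)}(z)$ and
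\[h_n(z)\le Cf_n(\omega_0)^{1-t_n}g_n(\omega_1)^{t_n}\le Cf_n\big(R_{k(n)}(z)\big)^{1-t}.\]
Apply Claim 2 to the least and the greatest element of $\mathcal N(z)$. It shows that $l$ or $k$ is constant on $\mathcal N(z)$. In the first case $\mathcal N(z)$ has at most two elements, so $\sum_nh_n(z)\le2C$. In the second case all the points $R_{k(n)}(z)$ are one point $x$, and H\"older's inequality gives
\[\sum_nh_n(z)\le C\sum_{n\in\mathcal N(z)}f_n(x)^{1-t}\le C(1+1/t)^t\le2C .\]
Thus $\lambda_{\eps,t}=\sum_n(e_{t_n})_\#\pi_n$ is at most $2C\mm$.

For a curve of $\pi_n$ of length $r$ we have $d^2(\omega_t,\omega_{t_n})\le r^2/n^2\le2\eps\,c(\omega_0,\omega_1)$. By (\ref{approx}) this tends to zero uniformly with $\eps$. Hence the plans $\pi^\eps=\sum_n\pi_n$ satisfy $\|(e_t)_\#\pi^\eps-\lambda_{\eps,t}\|_*\to0$. For $t>1/2$ we argue in the same way with the two endpoints exchanged. Lemma \ref{comp} now gives a limit $\pi$ with the stated bound, and $\pi$ is $1$-optimal by (\ref{approx}). \done

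Let $u$ be $1$-Lipschitz. We say that a geodesic $\omega$ \emph{follows} $u$ if $u(\omega_1)-u(\omega_0)=d(\omega_0,\omega_1)>0$. We then put $I_\omega=(u(\omega_0),u(\omega_1))$ and denote by $\hat\omega:I_\omega\to X$ the ray obtained by using $u$ as the parameter. Two such geodesics \emph{overlap} if their rays agree on a nonempty open interval.

\begin{lemma}\label{nb}
Let $\pi$ be concentrated on geodesics that follow $u$, and assume that $\sigma=\int_0^1(e_t)_\#\pi\,dt\ll\mm$. There are Borel maps $S_r:X\to X$, $r\in\Q$, and a $\sigma$-compact set $G$ of full $\pi$-measure such that, for every $\omega\in G$ and a.e.\ $s\in I_\omega$,
\begin{equation}\label{shift}
\hat\omega(s+r)=S_r(\hat\omega(s))\qquad\text{for all $r\in\Q$ with }s+r\in I_\omega .
\end{equation}
If $\omega,\omega'\in G$ overlap, then $\hat\omega=\hat\omega'$ on all of $I_\omega\cap I_{\omega'}$.
\end{lemma}
\textbf{Proof.} For $r\in\Q$ consider the measure
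\[\int\frac1{|I_\omega|}\int_{I_\omega\cap(I_\omega-r)}\delta_{(\hat\omega(s),\hat\omega(s+r))}\,ds\,d\pi(\omega).\]
Its marginals are at most $\sigma$. It is concentrated on the set where equality holds in the general inequality
\begin{equation}\label{trans}
d^2(x,y)\ge2r\big(u(y)-u(x)\big)-r^2,
\end{equation}
and this set is $d^2$-cyclically monotone. Proposition \ref{quad}, applied on increasing bounded sets, shows that the measure lies on the graph of a Borel map $S_r$. This gives (\ref{shift}). If $\omega,\omega'\in G$ overlap, choose $s$ at which the rays agree and (\ref{shift}) holds for both. The rays then agree on a dense subset of $I_\omega\cap I_{\omega'}$, hence on all of it. \done

\noindent\textbf{Proof of Theorem \ref{needle}.} Let $u$ be a $1$-Lipschitz potential for the transport of $f^+\mm$ to $f^-\mm$. Cut an optimal plan into countably many pieces with bounded supports and bounded marginal densities. Apply Proposition \ref{key} to the marginals of each piece, after multiplying them by a constant. We obtain a $1$-optimal geodesic plan $\pi=\sum_j\pi^j$ from $f^+\mm$ to $f^-\mm$, where each $\pi^j$ satisfies the assumptions of Lemma \ref{cont}. The end marginals are mutually singular, so almost every curve is nonconstant and follows $u$. Let $\sigma$ and $G$ be as in Lemma \ref{nb}.

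We identify a ray with its values at the rationals, using an isolated symbol $*$ outside its domain. Then $\Xi$ is a Borel subset of $(X\cup\{*\})^{\Q}$, and evaluation is Borel on $\Omega=\{(\xi,s);\ s\in I_\xi\}$.

\medskip
{\it Step 1: gluing the geodesics.} Call two elements of $G$ equivalent if they are joined by a finite chain in $G$ whose consecutive members overlap. We show that equivalent curves whose intervals meet must overlap.

If not, a shortest chain between them has intervals $I_1,\dots,I_k$ with $k\ge3$. Three open intervals that meet pairwise have a common subinterval. Hence, by Lemma \ref{nb} and minimality, $I_j\cap I_{j+2}=\emptyset$ for all $j$. Say that $I_3$ lies to the right of $I_1$. If $I_{j+2}$ lies to the right of $I_j$, then $\inf I_{j+2}\in I_{j+1}$. The interval $I_{j+3}$, if there is one, meets $I_{j+2}$ and misses $I_{j+1}$, so it lies to the right of $I_{j+1}$. By induction,
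\[\sup I_j\le\inf I_{j+2}<\sup I_{j+1}\qquad(1\le j\le k-2).\]
Hence $I_1\cap I_k=\emptyset$, a contradiction.

The rays of the class of $\omega$ therefore fit together into one map $\Phi_0(\omega)$ on an open interval. This map is $1$-Lipschitz and its composition with $u$ is the identity, so it is a ray. The overlap relation is $\sigma$-compact in $G\times G$, since it can be tested on closed rational intervals. So the equivalence relation is $\sigma$-compact too. For $a\in\Q$ and closed $F\subset X$, the set $\{\omega;\ \Phi_0(\omega)(a)\in F\}$ is the saturation of a $\sigma$-compact set, and is therefore $\sigma$-compact. Thus $\Phi_0$ is Borel.

\medskip
{\it Step 2: discarding the unused parts.} Let $\pi_\zeta$, $\zeta\in\Xi$, be the conditional measures of $\pi$ given $\Phi_0$. Let $J_\zeta$ be the union of the rational intervals $(a,b)$ such that
\begin{equation}\label{used}
\pi_\zeta\{\omega;\ [a,b]\subset I_\omega\}>0 .
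\end{equation}
There are only countably many rational intervals. So, after removing a null set from $G$, we have $I_\omega\subset J_{\Phi_0(\omega)}$ for all $\omega\in G$. Let $\Phi(\omega)$ be the restriction of $\Phi_0(\omega)$ to the component of $J_{\Phi_0(\omega)}$ that contains $I_\omega$. Components are described by finite chains of rational intervals, so $\Phi$ is Borel. It takes the same value on overlapping curves. Put
\[q=\Phi_\#\pi,\qquad\Sigma=\int\delta_{\Phi(\omega)}\otimes\frac{ds|_{I_\omega}}{|I_\omega|}\,d\pi(\omega).\]

The measures $\Sigma$ and $dq\,ds$ on $\Omega$ have the same null sets. It is clear that $\Sigma\ll dq\,ds$. Conversely, if $\Sigma(Z)=0$, then for a.e.\ $\omega$ the section of $Z$ at $\Phi(\omega)$ is Lebesgue null in $I_\omega$. By (\ref{used}), for a.e.\ $\zeta$ each component $J$ of $J_\zeta$ is covered by the intervals of countably many such curves, all with $\Phi(\omega)=\zeta|_J$. So the section of $Z$ at $\zeta|_J$ is null, and $Z$ is null for $dq\,ds$.

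\medskip
{\it Step 3: disintegration of $\mm$.} Choose a $\sigma$-compact set $W$ of pairs $(\omega,s)$ with $\omega\in G$ and $s\in I_\omega$, of full measure for $d\pi\,ds$. We can require that on $W$ the identity (\ref{shift}) holds and the density of $\sigma$ at $\hat\omega(s)$ is positive. Let $E=\{\hat\omega(s);\ (\omega,s)\in W\}$. This set is $\sigma$-compact, and $\sigma$ and $\mm|_E$ have the same null sets.

If two pairs in $W$ give the same point, then their curves overlap, by (\ref{shift}). Hence
\[Q(\hat\omega(s))=\Phi(\omega),\qquad(\omega,s)\in W,\]
defines a map on $E$. Its graph is analytic, so it is Borel. The map $\Psi=(Q,u):E\to\Omega$ pushes $\sigma$ to $\Sigma$, and evaluation is a left inverse of $\Psi$. By Step 2, $\Psi(E)$ has full measure for $dq\,ds$, and
\[\Psi_\#(\mm|_E)=e^{-V_\xi(s)}\,dq(\xi)\,ds\]
for a finite Borel function $V$. This is assertion 2, except for the convexity.

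\medskip
{\it Step 4: convexity.} Fix $r>0$ and a ball $B$. The restriction of $dq\,ds$ to $\{s\pm r\in I_\xi,\ \xi(s)\in B\}$ is finite. Push it forward to the geodesics $t\mapsto\xi(s+(2t-1)r)$. The endpoints of this plan lie in a $d^2$-cyclically monotone set, by (\ref{trans}) with $2r$ in place of $r$. By Step 3, its densities along a curve at the times $0,\frac12,1$ are $e^{V_\xi(s-r)}$, $e^{V_\xi(s)}$ and $e^{V_\xi(s+r)}$. Apply (\ref{point}), let $B$ increase to $X$, and use Fubini's theorem. For $q$-a.e.\ $\xi$, the function $U(s)=V_\xi(s)-Ks^2/2$ satisfies
\begin{equation}\label{mid}
2U(s)\le U(s-r)+U(s+r)\qquad\text{for a.e.\ $(s,r)$ with }s\pm r\in I_\xi .
\end{equation}

This forces $U$ to be locally essentially bounded. Indeed, let $J$ be a compact interval whose closed $2\delta$-neighborhood $J'$ lies in $I_\xi$. Choose $L$ so that $J'\cap\{|U|>L\}$ has measure less than $\delta/2$. For every $s\in J$, each of the pairs $(s-r,s+r)$ and $(s+r,s+2r)$ avoids this set for a positive measure of $r\in(0,\delta)$. By (\ref{mid}), $-3L\le U\le L$ a.e.\ on $J$. Now (\ref{mid}) gives $U''\ge0$ in the sense of distributions, so $U$ agrees a.e.\ with a convex function.

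\medskip
{\it Step 5: the endpoints.} Let $A\subset\Xi$ be Borel. For a.e.\ $t$ we have $\chi_{Q^{-1}(A)}(\omega_t)=\chi_A(\Phi(\omega))$ for $\pi$-a.e.\ $\omega$. Lemma \ref{cont}, applied to each $\pi^j$, extends this identity to $t=0$ and $t=1$. Take $A=\Xi$, and then let $A$ run through a countable separating family. We find that
\[\omega_0,\omega_1\in E\quad\text{and}\quad Q(\omega_0)=Q(\omega_1)=\Phi(\omega)\qquad\text{for $\pi$-a.e. }\omega.\]
This gives assertions 1 and 4, with $\gamma=(e_0,e_1)_\#\pi$. It also gives $Q_\#(f^\pm\mm)=q$, which is assertion 3. \done

\noindent\textbf{Proof of Theorem \ref{main} for $p=1$.} Write $\mu=\rho_0\mm$ and $\nu=\rho_1\mm$. We may assume that $f=\rho_0-\rho_1$ is nonzero, and we apply Theorem \ref{needle} to it. For a.e.\ $\xi$, the measures $\rho_0\mm_\xi$ and $\rho_1\mm_\xi$ are non-atomic and have the same finite mass. Read them on $I_\xi$, and let $F_{0,\xi}$ and $F_{1,\xi}$ be their distribution functions. These are jointly Borel in $(\xi,s)$, and so are their generalized inverses. Define
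\[T(x)=\xi\big(F_{1,\xi}^{-1}(F_{0,\xi}(u(x)))\big),\qquad\xi=Q(x),\]
which makes sense for $\mu$-a.e.\ $x\in E$, and put $T(x)=x$ elsewhere. Since $\rho_0=\rho_1$ a.e.\ outside $E$, we have $T_\#\mu=\nu$.

On the ray $\xi$ the cost of $T$ is $\int|F_{0,\xi}-F_{1,\xi}|\,ds$. This depends only on $f$, and it is also the least cost of transporting $f^+\mm_\xi$ to $f^-\mm_\xi$. Let $\gamma$ be the plan of assertion 4. Its conditional measure given $Q(x)=\xi$ is one such transport. Consequently
\[\int d(x,Tx)\,d\mu\le\int d(x,y)\,d\gamma=\int u\,d\nu-\int u\,d\mu .\]
Since $u$ is $1$-Lipschitz, the right side is at most the cost of any plan in $\Pi(\mu,\nu)$. \done

\noindent\textbf{Proof of Proposition \ref{ex}.} Take a unit vector $v$ outside the Cameron--Martin space of $\mm$. There are continuous linear functionals $L_k$ with $L_k(v)=1$ and $\|L_k\|_{L^2(\mm)}\le2^{-k}$. The set $A=\{x;\ L_k(x)\to0\}$ has full measure and meets each line parallel to $v$ at most once. Let $\nu$ be the average of the translates of $\mm$ by $v$ and by $2v$. The potential $\langle\cdot,v\rangle$ shows that every optimal plan moves mass parallel to $v$. Since $\nu$ is concentrated on $(A+v)\cup(A+2v)$, an optimal plan induced by a map would send $x$ to $x+v$ on some set $B$, and to $x+2v$ almost everywhere else. Then $\mm|_B=\mm/2$, which is impossible. \done

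\section{Uniqueness}
The proof of Theorem \ref{main} for $p>1$ has two parts. We first show that optimal geodesics with absolutely continuous marginals do not meet at intermediate times. We then construct such geodesics, with a density bound that loses nothing as $t\to0$.

\begin{lemma}\label{inj}
Let $p>1$, and let $\pi$ be a $p$-optimal geodesic plan with bounded support such that $(e_t)_\#\pi\ll\mm$ for all $t$. Then $e_t$ is essentially injective for each $t\in(0,1)$.
\end{lemma}
\textbf{Proof.} Let $\varphi,\psi$ be potentials for $d^p$. To a curve $\omega$ we attach the numbers
\[a=\varphi(\omega_0),\qquad b=\psi(\omega_1),\qquad r=d(\omega_0,\omega_1),\qquad w=a+b.\]
We consider only curves with $b-a=r^p$, which carry $\pi$. Suppose that $\omega_t=\omega'_{t'}$ with $t,t'\in(0,1)$. Put $P=tr$ and $R=(1-t)r$, and define $P',R'$ likewise. Then
\begin{equation}\label{cross}
b'-a\le(P+R')^p,\qquad b-a'\le(P'+R)^p .
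\end{equation}
Adding these inequalities and using strict convexity, we get $(P'-P)(R'-R)\le0$.

If $t=t'$, it follows that $r=r'$, and then (\ref{cross}) gives $a=a'$ and $b=b'$. So $r$ and $w$ are functions of $(\omega_t,t)$. In particular, curves of different lengths can be treated separately. Constant curves need no argument, so we may assume that $r\ge r_0>0$.

If $t<t'$, then $P\le P'$ and $R\ge R'$. The first inequality in (\ref{cross}) yields
\begin{align*}
a-a'&\ge(P'+R')^p-(P+R')^p\ge r_0^{p-1}(P'-P),\\
b-b'&\ge(P+R)^p-(P+R')^p\ge r_0^{p-1}(R-R').
\end{align*}
Also $t'-t=\big((P'-P)R+P(R-R')\big)/(rr')$. Hence
\[w-w'\ge r_0^p\,(t'-t).\]
For each fixed $z$, the function $t\mapsto w(z,t)$ thus has a Lipschitz inverse, so preimages of null sets are null. Under $d\pi\,dt$, the law of $(\omega_t,t)$ is absolutely continuous with respect to $d\mm\,dt$. By Fubini's theorem, the law of $(\omega_t,w)$ is absolutely continuous with respect to $d\mm\,dw$. Therefore the conditional measures $\pi_w$ of $\pi$ given $w$ satisfy
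\[\int_0^1(e_t)_\#\pi_w\,dt\ll\mm\]
for almost every $w$.

Fix such a $w$. Two curves at this level satisfy $b'-a=(r^p+r'^p)/2$, and so $d(\omega_0,\omega'_1)\ge(r+r')/2$. Let $u(z)=\inf\{d(z,\omega_0)-r/2\}$, the infimum being over the curves at level $w$. This function is $1$-Lipschitz, and each of these curves has $u(\omega_0)\le-r/2$ and $u(\omega_1)\ge r/2$. So they all follow $u$, with $I_\omega=(-r/2,r/2)$.

Now fix $t$. Form a plan $\tilde\pi_w$ as follows: given $\omega_t$, choose the parts of the curve before and after time $t$ independently, each with its conditional law under $\pi_w$. The two parts have the same speed, so the result is a geodesic that follows $u$. The marginals at all times are unchanged. By Lemma \ref{nb}, on a set of full $\tilde\pi_w$-measure either part determines the other. Since the parts are conditionally independent, both conditional laws are Dirac masses. Finally, $w$ is a function of $\omega_t$, so the conditional measures of $\pi$ given $e_t$ are Dirac masses as well. \done

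\begin{proposition}\label{sharp}
Let $1\le p<\infty$. Let $\mu\le M_0\mm$ and $\nu\le M_1\mm$ have equal masses and bounded supports at positive distance from each other. Assume that $Kd^2\ge\kappa$ on $\operatorname{supp}\mu\times\operatorname{supp}\nu$. Then $\mu$ and $\nu$ are joined by a $p$-optimal geodesic plan $\pi$ such that
\[(e_t)_\#\pi\le M_t\,\mm,\qquad M_t=M_0^{1-t}M_1^t\,e^{-\kappa t(1-t)/2},\qquad 0\le t\le1 .\]
\end{proposition}
\textbf{Proof.} {\it Step 1: the case $p=1$.} Apply Theorem \ref{needle} with $f^+\mm=\mu$ and $f^-\mm=\nu$. On the ray $\xi$, let $s_0,s_1:(0,1)\to I_\xi$ be the quantile functions of $f^+\mm_\xi$ and $f^-\mm_\xi$, and let $s_t=(1-t)s_0+ts_1$. Let $\pi$ be the image of $dq\,d\theta$ under the map that sends $(\xi,\theta)$ to the geodesic $t\mapsto\xi(s_t(\theta))$. It lifts the optimal map found in Section 3.

The density bounds give $e^{-V_\xi(s_i)}s_i'\ge1/M_i$ a.e., for $i=0,1$. The $K$-convexity of $V_\xi$ and the arithmetic-geometric mean inequality then give $e^{-V_\xi(s_t)}s_t'\ge1/M_t$. Since $s_t$ is increasing, for Borel $B\subset I_\xi$ we get
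\[|s_t^{-1}(B)|\le M_t\int_{s_t^{-1}(B)}e^{-V_\xi(s_t)}s_t'\,d\theta\le M_t\int_Be^{-V_\xi}\,ds .\]
Integration in $\xi$ proves the bound.

\medskip
{\it Step 2: an approximation for $p>1$.} Let $\gamma$ be optimal for $d^p$, with potentials $\varphi,\psi$. The distances between the two supports lie in an interval $[r_0,D]$ with $r_0>0$. Let $N$ be a large integer; the constants $C$ below do not depend on it. Define
\begin{align*}
Z_0&=\{x;\ \operatorname{dist}(\varphi(x),N^{-2}\Z)\le N^{-9/4}\ \text{ or }\ \operatorname{dist}(\varphi(x),N^{-1}\Z)\le N^{-9/8}\},\\
Z_1&=\{y;\ \operatorname{dist}(\psi(y),N^{-1}\Z)\le N^{-9/8}\}.
\end{align*}
We may add the same constant to both potentials. Averaging over constants in $[0,1]$, we can choose it so that $\mu(Z_0)+\nu(Z_1)\le CN^{-1/8}$.

Put $\bar\varphi=N^{-2}\lfloor N^2\varphi\rfloor$ and $\ell(s)=s^{1/p}$. By a \emph{block} we mean a rectangle of positive $\gamma$-measure of the form
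\[B=\{(x,y);\ \lfloor N\varphi(x)\rfloor=i,\ \lfloor N\psi(y)\rfloor=j\}.\]
On $B$, both $\psi(y)-\varphi(x)$ and $\psi(y)-\bar\varphi(x)$ are within $2/N$ of a fixed number $s_B\in[r_0^p,D^p]$. Between the marginals of $\gamma|_B$, take an optimal plan for the cost
\[c(x,y)=d(x,y)-\ell\big(\psi(y)-\bar\varphi(x)\big).\]
This cost becomes Lipschitz when the finitely many values of $\bar\varphi$ are recorded as an extra coordinate of $x$, so the facts of Section 2 apply.

Cut this plan into \emph{layers} according to the value of $\bar\varphi(x)$. On a layer, the second term of $c$ depends on $y$ alone. We may therefore replace each layer by the $1$-optimal geodesic plan that Step 1 provides between its marginals, and the resulting coupling $\gamma'_B$ is still optimal for $c$. Let $\pi_N$ be the sum of these geodesic plans over all blocks and layers. It joins $\mu$ to $\nu$, and each layer has marginal at most $M_t\mm$ at time $t$.

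On a block we have $d-\ell(\psi-\varphi)=c+g$, where
\[g=\ell(\psi-\bar\varphi)-\ell(\psi-\varphi)=\ell'(s_B)\big(\varphi(x)-\bar\varphi(x)\big)+O(N^{-3}).\]
The function $c+g$ is nonnegative and vanishes $\gamma$-a.e., and the main term of $g$ depends on $x$ alone. By the optimality of $\gamma'_B$,
\[\int(c+g)\,d\gamma'_B\le\int g\,d\gamma'_B-\int_Bg\,d\gamma\le CN^{-3}\gamma(B).\]
With the notation $a,b,r$ of Lemma \ref{inj}, we have $0\le r^p-(b-a)\le pD^{p-1}\big(r-\ell(b-a)\big)$. Therefore
\begin{equation}\label{excess}
\int\big(r^p-(b-a)\big)\,d\pi_N\le CN^{-3}.
\end{equation}
Call a curve \emph{regular} if $r^p-(b-a)\le N^{-5/2}$, $\omega_0\notin Z_0$ and $\omega_1\notin Z_1$. The $\pi_N$-measure of the other curves tends to zero.

\medskip
{\it Step 3: counting the layers over a point.} Fix $t\in(0,1)$. We discard a null set of curves so that, in each block, the endpoints lie in a $c$-cyclically monotone set. We claim that, for large $N$, two regular curves with $\omega_t=\omega'_t$ belong to the same block and the same layer.

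The function $r^p$ is uniformly convex on $[r_0,D]$. So there is $\beta>0$, independent of $N$, such that
\[b'-a\le\big(tr+(1-t)r'\big)^p\le t(b-a)+(1-t)(b'-a')+N^{-5/2}-\beta(r-r')^2 .\]
Together with the same inequality for the curves in the other order, this gives
\begin{equation}\label{level}
\big|(1-t)(a'-a)+t(b'-b)\big|+\beta(r-r')^2\le N^{-5/2}.
\end{equation}
Thus $r-r'=O(N^{-5/4})$, and so $(b'-b)-(a'-a)=O(N^{-5/4})$. Using (\ref{level}) again, both $a'-a$ and $b'-b$ are $O(N^{-5/4})$. For large $N$ this is less than $N^{-9/8}$, so the two curves belong to the same block.

Let $\bar a,\bar a'$ be their values of $\bar\varphi$, and suppose that $\bar a<\bar a'$. Then $a'-a\ge N^{-9/4}$. Since the curves meet, $d(\omega_0,\omega'_1)+d(\omega'_0,\omega_1)\le r+r'$. Cyclical monotonicity for $c$ therefore gives
\[\ell(b'-\bar a)-\ell(b'-\bar a')\le\ell(b-\bar a)-\ell(b-\bar a').\]
As $\ell$ is strictly concave, $s\mapsto\ell(s-\bar a)-\ell(s-\bar a')$ is strictly decreasing. Hence $b'\ge b$. Now (\ref{level}) gives $(1-t)N^{-9/4}\le N^{-5/2}$, which fails for large $N$. The claim is proved.

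The regular parts of the different layers thus have mutually singular marginals at time $t$, and the sum of these marginals is at most $M_t\mm$. Lemma \ref{comp} gives a limit $\pi$ of the plans $\pi_N$ with the required bound. By (\ref{excess}), it is $p$-optimal. \done

The complement of the diagonal in $X\times X$ can be divided into countably many bounded Borel rectangles, each with its two sides at positive distance. To see this, cover it by countably many such rectangles and take successive differences. Together with the diagonal, such a family will be called an \emph{admissible partition}.

\medskip
\noindent\textbf{Completion of the proof of Theorem \ref{main}.} Let $p>1$, and suppose that an optimal plan $\gamma$ is not induced by a map. Take a sequence of admissible partitions whose rectangles have diameters tending to zero, and such that the densities of $\mu$ and $\nu$ are bounded on the respective sides of each rectangle. If, in each partition, the restrictions of $\gamma$ to the members had mutually singular first marginals, then almost every conditional measure of $\gamma$ given $x$ would be a Dirac mass. So there are two members of one partition, a compact set $A$ with $\mm(A)>0$ and a constant $M_0>0$ such that both first marginals dominate $M_0\mm|_A$. Multiplying by functions of $x$, we obtain measures $\gamma^1,\gamma^2$ on these two members, with $\gamma^1+\gamma^2\le\gamma$, whose first marginals both equal $M_0\mm|_A$.

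Join the marginals of $\gamma^i$ by the plan $\pi^i$ of Proposition \ref{sharp}, or by constant curves if $\gamma^i$ lies on the diagonal. In either case $(e_t)_\#\pi^i\le(M_0+o(1))\mm$ as $t\to0$. The sum $\pi^1+\pi^2$ is $p$-optimal. The two plans are mutually singular, because their endpoints lie in different members of the partition. By Lemma \ref{inj}, their marginals at any time $t\in(0,1)$ are mutually singular too.

If $D$ bounds the lengths of the curves, these marginals are concentrated in the closed $tD$-neighborhood $A_t$ of $A$. Hence
\[2M_0\,\mm(A)\le(M_0+o(1))\,\mm(A_t).\]
This is impossible, since $\mm(A_t)\to\mm(A)$ as $t\to0$. Every optimal plan is therefore induced by a map. Optimal plans exist, and the average of two of them is optimal, so there is exactly one. \done

\noindent\textbf{Proof of Theorem \ref{cdp}.} Let $p>1$, $\mu=\rho_0\mm$ and $\nu=\rho_1\mm$, and let $\gamma$ be the optimal plan. Choose an admissible partition such that $\log\rho_0(x)$, $\log\rho_1(y)$ and $Kd^2(x,y)$ oscillate by at most $1/k$ on each rectangle of positive $\gamma$-measure. Apply Proposition \ref{sharp} to the marginals of $\gamma$ on each such rectangle, and use constant curves on the diagonal. The sum $\pi_k$ is $p$-optimal, and its pieces are mutually singular. By Lemma \ref{inj}, so are their marginals at any time $t\in(0,1)$. The diagonal piece has density at most $\min(\rho_0,\rho_1)$. Hence the density $\rho_t$ of $(e_t)_\#\pi_k$ satisfies, $\pi_k$-almost everywhere,
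\[\log\rho_t(\omega_t)\le(1-t)\log\rho_0(\omega_0)+t\log\rho_1(\omega_1)-\frac K2t(1-t)d^2(\omega_0,\omega_1)+\frac2k .\]
These densities are bounded independently of $k$, $t$ and $p$. Integrate the inequality and let $k\to\infty$, using Lemma \ref{comp} and the weak lower semicontinuity of $\Ent$ on measures supported in a fixed bounded set. This gives a $p$-optimal plan satisfying (\ref{ent}). Since $d^p\to d$ uniformly on bounded sets, the same compactness argument as $p\downarrow1$ gives the case $p=1$. \done

\begin{thebibliography}{99}
\bibitem{ACCMS} A. Akdemir, F. Cavalletti, A. Colinet, R. McCann, F. Santarcangelo, Independence of synthetic curvature dimension conditions on transport distance exponent, Trans. Amer. Math. Soc. 374 (2021).
\bibitem{Am} L. Ambrosio, Lecture notes on optimal transport problems, Lecture Notes in Math. 1812, Springer, 2003.
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, Metric measure spaces with Riemannian Ricci curvature bounded from below, Duke Math. J. 163 (2014).
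\bibitem{BC} S. Bianchini, F. Cavalletti, The Monge problem for distance cost in geodesic spaces, Comm. Math. Phys. 318 (2013).
\bibitem{Bo} V. I. Bogachev, Measure Theory, Vol. II, Springer, 2007.
\bibitem{CFM} L. Caffarelli, M. Feldman, R. McCann, Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs, J. Amer. Math. Soc. 15 (2002).
\bibitem{Ca1} F. Cavalletti, The Monge problem in Wiener space, Calc. Var. Partial Differential Equations 45 (2012).
\bibitem{Ca2} F. Cavalletti, Monge problem in metric measure spaces with Riemannian curvature-dimension condition, Nonlinear Anal. 99 (2014).
\bibitem{CH} F. Cavalletti, M. Huesmann, Existence and uniqueness of optimal transport maps, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015).
\bibitem{CMi} F. Cavalletti, E. Milman, The globalization theorem for the curvature-dimension condition, Invent. Math. 226 (2021).
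\bibitem{CM1} F. Cavalletti, A. Mondino, Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds, Invent. Math. 208 (2017).
\bibitem{CM2} F. Cavalletti, A. Mondino, Optimal maps in essentially non-branching spaces, Commun. Contemp. Math. 19 (2017).
\bibitem{EG} L. C. Evans, W. Gangbo, Differential equations methods for the Monge--Kantorovich mass transfer problem, Mem. Amer. Math. Soc. 137 (1999).
\bibitem{FM} M. Feldman, R. McCann, Monge's transport problem on a Riemannian manifold, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{Gi} N. Gigli, Optimal maps in non branching spaces with Ricci curvature bounded from below, Geom. Funct. Anal. 22 (2012).
\bibitem{GRS} N. Gigli, T. Rajala, K.-T. Sturm, Optimal maps and exponentiation on finite dimensional spaces with Ricci curvature bounded from below, J. Geom. Anal. 26 (2016); arXiv:1305.4849.
\bibitem{Ke1} M. Kell, On interpolation and curvature via Wasserstein geodesics, Adv. Calc. Var. 10 (2017).
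\bibitem{Ke2} M. Kell, Transport maps, non-branching sets of geodesics and measure rigidity, Adv. Math. 320 (2017).
\bibitem{Kl} B. Klartag, Needle decompositions in Riemannian geometry, Mem. Amer. Math. Soc. 249 (2017).
\bibitem{LV} J. Lott, C. Villani, Ricci curvature for metric-measure spaces via optimal transport, Ann. of Math. 169 (2009).
\bibitem{Mo} A. Moameni, A characterization for solutions of the Monge--Kantorovich mass transport problem, Math. Ann. 365 (2016).
\bibitem{No} V. Nolot, Monge problem on infinite dimensional Hilbert space endowed with suitable Gaussian measure, preprint.
\bibitem{RS} T. Rajala, K.-T. Sturm, Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces, Calc. Var. Partial Differential Equations 50 (2014); arXiv:1207.6754.
\bibitem{Sa} F. Santambrogio, Absolute continuity and summability of transport densities: simpler proofs and new estimates, Calc. Var. Partial Differential Equations 36 (2009).
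\bibitem{St} K.-T. Sturm, On the geometry of metric measure spaces I, II, Acta Math. 196 (2006).
\bibitem{Su} V. N. Sudakov, Geometric problems in the theory of infinite-dimensional probability distributions, Proc. Steklov Inst. Math. 141 (1979).
\bibitem{TW} N. Trudinger, X.-J. Wang, On the Monge mass transfer problem, Calc. Var. Partial Differential Equations 13 (2001).
\bibitem{V} C. Villani, Optimal Transport, Old and New, Springer, 2009.
\end{thebibliography}

\end{document}
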